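# Formulas of optimal length for the highest Ehrhart coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldoni, Berline and Vergne expressed the $r+1$ highest Ehrhart coefficients of a rational polytope through lattice sums in dimension at most $r$. We prove a sharp quantitative form of their theorem. For simplicial cones of dimension $d$ and index at most $D$, the worst-case number of terms of index at most $K$ that are needed is $\Theta_r\big(d^r(\log 2D/\log 2K)^{r-1}\big)$. For bounded $K$, the best previous exponent of $\log D$ was asymptotic to $r\ln r$. We obtain an algorithm whose exponent is linear in $r$, and we show that the exponent cannot be made constant unless $\mathrm{FPT}=\mathrm{W}[1]$.

## 1. Introduction

### 1.1 Setting

Let $V$ be a $d$-dimensional real vector space with a lattice $\Lambda$. All subspaces and cones are rational, and simplicial cones are full-dimensional. A quotient $V/L$ carries the projected lattice $\Lambda_{V/L}$. Lebesgue measures are normalized by the relevant lattices. We write $[X]$ for the indicator function of $X$.

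A *frame* is a vector space basis consisting of lattice vectors. Its *index* is the index of the sublattice it generates. The index of a simplicial cone is the least index of a frame generating it.

For a subspace $L$ and a polyhedron $P$, the mixed generating function is
$$S^L(P)(\xi)=\sum_{y\in\Lambda_{V/L}}\int_{P\cap(y+L)}e^{\langle \xi,x\rangle}\,dx,$$
continued meromorphically. Put $S=S^{\{0\}}$ and $I=S^V$. Near $\xi=0$, each of these functions $f$ is a sum of homogeneous rational components $f_{[j]}$ of degrees $j\ge -d$.

By Brion's theorem, the $r+1$ highest weighted Ehrhart coefficients of a polytope are determined by the components of degree at most $r-d$ of $S(s+C)$, where $C$ runs over its vertex cones.

**Definition.** A *formula of order $r$, index at most $K$ and length $n$* for a cone $C$ is an identity
$$S(s+C)_{[j]}=\sum_{i=1}^n c_i\,S^{L_i}(s+U_i)_{[j]}\qquad(s\in V,\ j\le r-d).\tag{1}$$
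Here $c_i\in\mathbb C$, each $U_i$ is a simplicial cone, $L_i$ is the span of a face of $U_i$ of codimension at most $r$, and the projected cone $U_i/L_i$ has index at most $K$.

Each term is an explicit sum of at most $K$ elementary products; see (2). So the length and the index together measure the cost of a formula.

### 1.2 Previous results

Building on Barvinok [6], Baldoni, Berline and Vergne [1] proved that the relevant components of $S(s+C)$ equal those of a combination of the $S^L(s+C)$. For a simplicial cone of index $D$, their main theorem is a formula of length at most $\sum_{k\le r}\binom dk$ and index at most $D$. This index can be exponential in the input size.

Baldoni, Berline, De Loera, Köppe and Vergne [2] combined that theorem with Barvinok's signed decomposition [5, 7]. They obtained formulas of index $1$ and, for simple polytopes, a polynomial-time algorithm for each fixed $r$. The papers [3, 4] extend the theory to real parameters.

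Barvinok's recursion replaces an $r$-dimensional cone of index $D$ by at most $r$ cones of index at most $D^{1-1/r}$. The resulting bound on the length is
$$O_r\big(d^r(\log D)^{\theta_r}\big),\qquad \theta_r=\frac{\ln r}{\ln\frac r{r-1}}\sim r\ln r .$$

The case $r=d$ contains lattice point counting. Some surveys quote a running time with exponent $O(d)$ for that problem, but the analysis of the recursion gives exponent $O(d\log d)$. The latter bound is recorded in [11], and is given as the best known in October 2026 in [8]. The recent alternative of Xin and Zhang [15] is also recursive and states a bound of the form $(\log D)^{O_d(1)}$.

### 1.3 New results

Let $\operatorname{len}(d,r,D,K)$ be the least $n$ such that every $d$-dimensional simplicial cone of index at most $D$ has a formula of order $r$, index at most $K$ and length at most $n$.

**Theorem 1.** Let $1\le r\le d$, $D\ge2$ and $1\le K\le D$. Then
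$$\operatorname{len}(d,r,D,K)=\Theta_r\!\left(d^r\Big(\frac{\log 2D}{\log 2K}\Big)^{r-1}\right),$$
with constants depending only on $r$. Explicitly, index $(4r)^{r/2}$ is achieved with length at most $1+\sum_{k=1}^r\binom dk(\log_2D)^{k-1}$.

The upper bound at $K=D$ is the theorem of [1] for simplicial cones. At $K=1$, Theorem 1 lowers the exponent of $\log D$ for every $r\ge3$:

| $r$ | 3 | 4 | 5 | 10 |
|---|---|---|---|---|
| previous exponent $\theta_r$ | 2.71 | 4.82 | 7.21 | 21.85 |
| optimal exponent | 2 | 3 | 4 | 9 |

The proof also determines the optimal size of Barvinok's decomposition.

**Corollary 2.** Modulo lower-dimensional cones, every $d$-dimensional simplicial cone of index at most $D$, where $D\ge2$, is a signed sum of $O_d((\log D)^{d-1})$ unimodular cones. This order is optimal, even if arbitrary complex coefficients are allowed.

Now let $P\subset\mathbb R^d$ be a full-dimensional rational polytope. Suppose it is given by $\nu$ pairs $(s,C)$, each a vertex and a simplicial cone, such that $S(tP)=\sum S(ts+C)$ for all $t>0$. For a simple polytope, take the vertex cones. For any other polytope, triangulate the normal cones and dualize [7]. For a rational linear form $\ell$ and an integer $N\ge0$, write
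$$\sum_{x\in tP\cap\mathbb Z^d}\ell(x)^N=\sum_{j=0}^{d+N}E_j(t)\,t^j$$
with periodic coefficients $E_j$. Every polynomial weight is a linear combination of such powers.

**Theorem 3.** Suppose the cones are given by frames of index at most $D$, where $D\ge2$. Let $\Phi$ bound $N$ and the bit lengths of $\ell$ and of each pair $(s,C)$. Given $1\le r\le d$, a deterministic algorithm computes $E_{d+N},\dots,E_{d+N-r}$, as polynomials in fractional parts of affine functions of $t$, in time
$$\nu\cdot 2^{O(r)}(d/\sqrt r)^r(\log_2D)^{r-1}\,\Phi^{O(1)}\ \le\ \nu\,\Phi^{2r+O(1)}.$$
All implied constants are absolute. In particular, the integer points of a polytope in $\mathbb R^d$ given by inequalities of bit length $\Phi$ can be counted in time $\Phi^{O(d)}$.

The lower bound of Theorem 1 concerns only formulas of the shape (1). The next result applies to all algorithms. The problem $k$-SUM asks whether one can choose one integer from each of $k$ lists so that the sum is zero.

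**Theorem 4.** Let $k$ be even and $n,A\ge2$. An instance of $k$-SUM with lists of $n$ integers in $[-A,A]$ reduces, in time $k^{O(k)}(n\log A)^{O(1)}$, to counting the integer points of $(6k)!$ rational simplices of dimension $6k$ and bit length $k^{O(1)}n\log(nA)$.

Hence counting integer points in a simplex is $\mathrm W[1]$-hard, under Turing reductions, when parameterized by the dimension. Unless $\mathrm{FPT}=\mathrm W[1]$, the time in Theorem 3 cannot be improved to $f(r)\Phi^{O(1)}$, even for simplices with $d=r$ and $N=0$.

## 2. Two known lemmas

Put $M^L_U(s,\xi)=e^{-\langle\xi,s\rangle}S^L(s+U)(\xi)$. Identity (1) is equivalent to the same identity for the functions $M$. With $B_n$ the Bernoulli polynomials, put
$$\beta(y,z)=\frac{e^{yz}}{1-e^z}=-\sum_{n\ge0}B_n(y)\frac{z^{n-1}}{n!}.$$

Let $U$ be generated by a basis $W=(w_1,\dots,w_d)$, with dual basis $(w_i^*)$. Let $L$ be the span of $w_{k+1},\dots,w_d$. Suppose $w_1,\dots,w_k$ project to a frame of $V/L$, and let $G$ be the quotient of $\Lambda_{V/L}$ by the lattice this frame generates. Summing geometric series on each coset gives
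$$M_U^L(s,\xi)=\frac{|\det_\Lambda W|}{|G|}\sum_{g\in G}\ \prod_{i\le k}\beta\big(\{\langle w_i^*,g-s\rangle\},\langle\xi,w_i\rangle\big)\prod_{i>k}\frac{-1}{\langle\xi,w_i\rangle}.\tag{2}$$

**Lemma 5** ([1, 2]). Let $C$ be generated by a frame $v_1,\dots,v_d$, and let $L_J=\operatorname{span}(v_i:i\notin J)$. Put $\rho_k=\sum_{i=0}^{r-k}(-1)^i\binom{d-k}i$. Then $S(s+C)$ and $\sum_{|J|\le r}\rho_{|J|}S^{L_J}(s+C)$ agree in degrees at most $r-d$.

*Proof.* Put $z_i=\langle\xi,v_i\rangle$. The group $G_0=\Lambda/\sum\mathbb Zv_i$ surjects onto the group $G$ attached to each $L_J$. So (2) gives
$$M_C^{L_J}=\sum_{g\in G_0}\prod_{i\in J}\beta(\{\langle v_i^*,g-s\rangle\},z_i)\prod_{i\notin J}\frac{-1}{z_i}.$$
Define $R_J$ by the same expression, with $\beta(y,z)$ replaced by the holomorphic function $\beta(y,z)+1/z$. Then $M_C^{L_J}=\sum_{J'\subseteq J}R_{J'}$, and $R_J$ has no component of degree below $|J|-d$. Thus $M_C^{\{0\}}$ agrees with $\sum_{|J|\le r}R_J$ in degrees at most $r-d$. By Möbius inversion, this sum equals $\sum_{|J|\le r}\rho_{|J|}M_C^{L_J}$. ∎

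The next lemma is the half-open cone technique of Brion–Vergne and Köppe–Verdoolaege [12].

**Lemma 6.** Let $C$ be simplicial. Suppose
$$[C]=\sum_W\epsilon_W[\operatorname{cone}W]\quad\text{off finitely many hyperplanes},\tag{3}$$
where $\epsilon_W=\pm1$, and one linear form is positive on the generators of $C$ and on all the frames $W$. Then
$$S(s+C)=\sum_W\pm S(s+\operatorname{cone}W')\quad\text{for all }s,$$
where $W'$ arises from $W$ by negating some vectors. The signs and the $W'$ do not depend on $s$.

*Proof.* By local constancy, (3) holds off the facet hyperplanes of the cones involved. Choose $y$ in the interior of $C$ and off these hyperplanes. Evaluate (3) at $x+\delta y$ and let $\delta\downarrow0$. We obtain an identity valid at every $x$. In it, $C$ is unchanged, and the inequality $\langle w_i^*,x\rangle\ge0$ of $\operatorname{cone}W$ becomes strict when $\langle w_i^*,y\rangle<0$.

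Translate by $s$ and sum $e^{\langle\xi,x\rangle}$ over the lattice, in a common domain of convergence. As in (2), each sum splits into products of geometric series. For each strict inequality use the meromorphic identity
$$\sum_{\lambda\in\alpha+\mathbb Z,\ \lambda>0}e^{\lambda z}=-\sum_{\lambda\in\alpha+\mathbb Z,\ \lambda\le0}e^{\lambda z}.$$
This closes the facet and replaces $w_i$ by $-w_i$. ∎

## 3. The upper bound

Like Barvinok, we use Minkowski's theorem, but we do not recurse. We choose a short vector for each diagonal rescaling of the lattice and assemble these vectors by the degree argument behind Sperner's lemma. Topological degree was used to produce signed cone decompositions in number fields by Diaz y Diaz and Friedman [9].

**Proposition 7.** Let $C$ be generated by a frame of index $D$ in a lattice $\Gamma$ of rank $k$. Let $q\ge2$ be an integer and $m=\max(1,\lfloor\log_qD\rfloor)$. Then the hypothesis of Lemma 6 holds with at most $m^{k-1}$ frames, each of index less than $(q\sqrt k)^k$.

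*Proof.* If $k=1$ or $D<q$, take $C$ itself with primitive generators. Otherwise $q^m\le D<q^{m+1}$. Use the given frame as the standard basis. Then $C=\mathbb R_{\ge0}^k$, and $\Gamma\supseteq\mathbb Z^k$ has covolume $1/D$.

*Step 1: a triangulation.* Let
$$\Delta_m=\{a\in\mathbb R^k_{\ge0}:a_1+\dots+a_k=m\}.$$
In the coordinates $\tau_i=a_1+\dots+a_i$, this is the simplex $0\le\tau_1\le\dots\le\tau_{k-1}\le m$. The hyperplanes $\tau_i\in\mathbb Z$ and $\tau_i-\tau_j\in\mathbb Z$ cut it into $m^{k-1}$ simplices. This is Freudenthal's triangulation. Its simplices are obtained by sorting coordinates in the sets
$$c+\{0\le f_1\le\dots\le f_{k-1}\le1\},\qquad c\in\{0,\dots,m-1\}^{k-1}.$$

The vertices of each simplex $\sigma$ form a path of $k-1$ steps. Each step raises one $\tau_i$ by $1$, so it adds $e_i-e_{i+1}$ to $a$. Hence the coordinatewise minimum $\mu$ of the vertices $a$ of $\sigma$ satisfies
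$$\mu_1+\dots+\mu_k\ge m-k+1.\tag{4}$$

*Step 2: short vectors.* Put $A_a=\operatorname{diag}(q^{a_1},\dots,q^{a_k})$. For each $a\in\Delta_m\cap\mathbb Z^k$ we choose $w(a)\in\Gamma\setminus\{0\}$ with
$$\|A_aw(a)\|_2\le\sqrt k.\tag{5}$$

- If $a$ is on the boundary of $\Delta_m$, there is an $i$ with $a_i=0$ and $a_{i-1}>0$, indices being taken modulo $k$. Take the least such $i$ and put $w(a)=e_i$. Then $\|A_aw(a)\|_2=1$.
- Otherwise, let $A_aw(a)$ be a shortest nonzero vector of $A_a\Gamma$, with its first nonzero coordinate positive. This lattice has covolume $q^m/D\le1$. By Minkowski's theorem it has a nonzero point in $[-1,1]^k$, so (5) holds.

For a simplex $\sigma$, let $W_\sigma$ be the matrix whose columns are the $w(a)$ for the vertices $a$ of $\sigma$. Since $\mu\le a$ coordinatewise, every column of $A_\mu W_\sigma$ has length at most $\sqrt k$. Hadamard's inequality and (4) give
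$$D\,|\det W_\sigma|\le D\,q^{-(m-k+1)}k^{k/2}<(q\sqrt k)^k .$$
So each nonsingular $W_\sigma$ is a frame of the required index.

*Step 3: the identity.* The finitely many vectors $w(a)$ are lexicographically positive, and they include $e_1,\dots,e_k$. Choose a linear form $\varphi$ that is positive on all of them. Let $\Pi=\{\varphi=1\}$.

Define $F:\Delta_m\to\Pi$ to be affine on each $\sigma$, with $F(a)=w(a)/\varphi(w(a))$ at the vertices. Let $F_0:\Delta_m\to C\cap\Pi$ be the affine bijection with $F_0(me_{i-1})=e_i/\varphi(e_i)$. Orient $\Pi$ by $F_0$.

By the boundary rule of Step 2, both $F$ and $F_0$ map the facet $a_{i-1}=0$ into the facet $x_i=0$ of $C\cap\Pi$. The straight-line homotopy between them therefore maps $\partial\Delta_m$ into $\partial(C\cap\Pi)$. For $y\in\Pi\setminus\partial(C\cap\Pi)$, homotopy invariance of the Brouwer degree gives
$$\deg(F,y)=\deg(F_0,y)=[C](y).$$

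Off finitely many hyperplanes, $\deg(F,y)=\sum_\sigma\epsilon_\sigma[\operatorname{cone}W_\sigma](y)$. Here $\sigma$ runs over the simplices with $W_\sigma$ nonsingular, and $\epsilon_\sigma$ is the orientation sign of $F|_\sigma$. By homogeneity, (3) holds on $\{\varphi>0\}$. Both sides vanish on $\{\varphi<0\}$. ∎

Up to lattice isomorphism there are only finitely many $k$-dimensional simplicial cones of index less than $(2\sqrt k)^k$, and each has a unimodular triangulation. Taking $q=2$, we conclude that (3) also holds with $O_k((\log 2D)^{k-1})$ frames of index $1$. This proves the upper bound in Corollary 2.

**Proof of the upper bounds in Theorem 1.** Start from Lemma 5. Fix $J$ with $1\le|J|=k\le r$, put $L=L_J$, and identify $V/L$ with $V_J=\operatorname{span}(v_i:i\in J)$. Write $s=s'+s''$ with $s'\in V_J$ and $s''\in L$. For any simplicial cone $U'$ in $V_J$, the definition of $S^L$ gives
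$$S^{L}\big(s+U'+(C\cap L)\big)=S(s'+U')\cdot I\big(s''+(C\cap L)\big).$$
The first factor uses the projected lattice, and the second is an integral in $L$.

The projected frame $(v_i)_{i\in J}$ has index at most $D$. Apply Proposition 7 and Lemma 6 to $C/L$ and multiply by the second factor. This writes $S^{L}(s+C)$ as a signed sum of at most $\max(1,\log_qD)^{k-1}$ terms of the kind allowed in (1), of index less than $(q\sqrt r)^r$.

Taking $q=2$ and summing over $J$ gives the explicit bound.

If $K\ge(2\sqrt r)^{2r}$, take $q=\lfloor K^{1/r}/\sqrt r\rfloor\ge K^{1/(2r)}$. If $K$ is smaller, use the unimodular refinement above. In both cases each $J$ contributes $O_r((\log2D/\log2K)^{r-1})$ terms of index at most $K$. ∎

## 4. The lower bound

We show that a cone of small index can account for only a few of the rescalings used in Section 3.

Let $\Gamma\supseteq\mathbb Z^r$ be a lattice of covolume $1/p$. Put $m=\lfloor\log_2p\rfloor$ and $A_a=\operatorname{diag}(2^{a_1},\dots,2^{a_r})$. In this section $\|\cdot\|$ is the maximum norm, and implied constants depend only on $r$. Call $a\in\Delta_m\cap\mathbb Z^r$ *thick* if $\|A_aw\|\ge1/8$ for all $w\in\Gamma\setminus\{0\}$.

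**Lemma 8.** Suppose $I(\mathbb R_{\ge0}^r)=\sum_{j=1}^nc_jI(\operatorname{cone}W_j)$, where $c_j\in\mathbb C$ and the $W_j$ are frames of $\Gamma$ of index at most $K$. Then there are $O(n(\log2K)^{r-1})$ thick points.

*Proof.* Let $X,Y$ be independent and uniform in $(0,1)^r$. For a thick point $a$ and one of the frames $W$, let $b_1,\dots,b_r$ be the columns of $A_aW$, with dual basis $(b_i^*)$. Note that
$$1/2\le|\det A_aW|\le K.\tag{6}$$
Let $\mathcal E(a,W)$ be the event that $\langle Y,b_i\rangle\langle b_i^*,X\rangle>0$ for all $i$.

*Step 1: for each $a$, almost surely some $\mathcal E(a,W_j)$ occurs.* We use Lawrence–Varchenko polarization. Put $\eta=A_aY$. Almost surely $\eta$ vanishes on no vector of any $W_j$. Negate the vectors on which $\eta$ is negative, and call the resulting cones $U_j^\eta$. By (2), $I(U_j^\eta)=\pm I(\operatorname{cone}W_j)$. Hence, with suitable signs,
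$$e^{-\langle\eta,x\rangle}\Big([\mathbb R^r_{\ge0}](x)-\sum_j\pm c_j[U_j^\eta](x)\Big)$$
is integrable and has Fourier transform zero. It therefore vanishes almost everywhere. So, almost surely, the point $x=A_a^{-1}X$ of the positive orthant lies in the interior of some $U_j^\eta$. This is the event $\mathcal E(a,W_j)$.

*Step 2: a probability bound.* Let $H=H(a,W)=\max_i\|b_i\|$. Thickness gives $\prod\|b_i\|\ge8^{1-r}H$, and (6) gives $\prod\|b_i^*\|\ge1/(r!K)$. So some $i$ satisfies
$$\lambda:=\|b_i\|\,\|b_i^*\|\gg(H/K)^{1/r}.$$

On $\mathcal E(a,W)$, the $r$ numbers $\langle Y,b_l\rangle\langle b_l^*,X\rangle$ are positive and sum to $\langle Y,X\rangle\le r$. Thus one of
$$|\langle Y,b_i\rangle|/\|b_i\|,\qquad|\langle b_i^*,X\rangle|/\|b_i^*\|$$
is at most $\sqrt{r/\lambda}$.

For $v\neq0$ we have $\Pr(|\langle Y,v\rangle|\le\delta\|v\|)\le2\delta$. To see this, condition on all coordinates of $Y$ except one at which $|v_l|$ is largest. The same holds for $X$. Consequently
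$$\Pr\mathcal E(a,W)\ll(K/H)^{1/(2r)}.$$

*Step 3: summing over $a$.* Let $\kappa_l$ be the norm of row $l$ of $W$. The rows of $A_aW$ have norms $2^{a_l}\kappa_l$, and by (6) their product is at least $1/(2\,r!)$. If $H\le T$, then every $2^{a_l}\kappa_l$ lies in $[T^{1-r}/(2\,r!),\,T]$. Since $\sum a_l$ is fixed, for $T\ge1$ this leaves $O((\log2T)^{r-1})$ choices of $a$.

Group the thick points by the least $h\ge0$ with $H\le2^hK$. For $h=0$ bound the probability by $1$, and otherwise use Step 2. This gives
$$\sum_{a\text{ thick}}\Pr\mathcal E(a,W)\ll\sum_{h\ge0}(h+\log2K)^{r-1}2^{-h/(2r)}\ll(\log2K)^{r-1}.$$
Sum over the $n$ frames. By Step 1, each thick point contributes at least $1$ to the total. ∎

**Lemma 9.** Let $p$ be prime, let $u$ be uniform in $\{1,\dots,p-1\}^r$, and let $\Gamma=\mathbb Z^r+\mathbb Zu/p$. The expected number of thick points is at least $(\log_2p)^{r-1}/(2(r-1)!)$.

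*Proof.* If $a$ is not thick, there is a nonzero $z\in\mathbb Z^r$ with $z/p\in\Gamma$ and $|z_i|<p2^{-a_i}/8$ for all $i$. Modulo $p$, such a $z$ is a nonzero multiple of $u$. In particular, all $z_i\ne0$.

The number of vectors with $0<|z_i|<p2^{-a_i}/8$ is at most $4^{-r}p^r2^{-m}\le2\cdot4^{-r}p^{r-1}$. Each is a multiple of $u$ modulo $p$ with probability $(p-1)^{1-r}$. So $a$ fails to be thick with probability at most $2^{-r}\le1/2$. There are $\binom{m+r-1}{r-1}\ge(\log_2p)^{r-1}/(r-1)!$ points $a$. ∎

By Bertrand's postulate there is a prime $p$ with $\sqrt D\le p\le D$. Since $I$ vanishes on lower-dimensional cones, Lemmas 8 and 9 with $r=d$ complete the proof of Corollary 2.

**Proof of the lower bound in Theorem 1.** With this $p$, take $C=\mathbb R^d_{\ge0}$ and $\Lambda=\mathbb Z^d+\mathbb Zu/p$, where $u\in\{1,\dots,p-1\}^d$. The index of $C$ is at most $D$. For $|J|=r$, the projected lattice in $V/L_J$ is $\Gamma_J=\mathbb Z^J+\mathbb Zu_J/p$. By Lemma 9 and linearity of expectation, we can choose $u$ so that the lattices $\Gamma_J$ have $\gg d^r(\log2D)^{r-1}$ thick points in total.

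Consider any formula (1) for $C$. We use the Poisson formula of [3]: the Fourier coefficient at $\gamma\in\Lambda^*$ of the $\Lambda$-periodic function $s\mapsto M^L_U(s,\xi)_{[j]}$ equals $I(U)(\xi+2\pi\mathrm i\gamma)_{[j]}$ if $\gamma\in L^\perp$, and equals $0$ otherwise.

Fix $L=L_J$ with $|J|=r$. If $L_i\ne L$, then $L_i^\perp\cap L^\perp$ is a proper subspace of $L^\perp$, because $\dim L_i^\perp\le r$. Take $\gamma\in\Lambda^*\cap L^\perp$ outside these subspaces. Require also that $\gamma$ be nonzero on every generator of $C$ or of a $U_i$ that is not in $L$.

Compare Fourier coefficients at $\gamma$ in degree $r-d$, and cancel the factor $(2\pi\mathrm i)^{-r}$. We get
$$I(C\cap L)(\xi)\,I(C/L)(\gamma)=\sum_{i:\,L_i=L}c_i\,I(U_i\cap L)(\xi)\,I(U_i/L)(\gamma),$$
where the integrals are taken in $L$ and in $V/L$. The permitted $\gamma$ are Zariski dense in $L^\perp$. Fixing a generic $\xi$, we see that $I(C/L)$ is a linear combination of the $I(U_i/L)$ with $L_i=L$.

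By Lemma 8, the number of such $i$ is at least a constant times the number of thick points of $\Gamma_J$, divided by $(\log2K)^{r-1}$. Different sets $J$ use different indices $i$. Summing over $J$ finishes the proof. ∎

## 5. Proof of Theorem 3

Take the component of degree $N$ in
$$S(tP)=\sum_{(s,C)} e^{t\langle\xi,s\rangle}M_C^{\{0\}}(ts,\xi).$$
For the weight $\langle\xi,x\rangle^N$ this gives the coefficients
$$E_{d+N-j}(t;\xi)=\frac{N!}{(d+N-j)!}\sum_{(s,C)}\langle\xi,s\rangle^{d+N-j}\,M_C^{\{0\}}(ts,\xi)_{[j-d]}.\tag{7}$$
They have a common period $t_0$ in $t$. Interpolation at $t,t+t_0,t+2t_0,\dots$ shows that each is a polynomial in $\xi$. We need its value at $\xi=\ell$, for $j\le r$.

**Constructing the formula.** For each $C$, run the construction of Section 3 with $q=2$.

- Bases of projected lattices and coset representatives come from Hermite normal forms.
- The simplices $\sigma$ are enumerated as in Step 1 of Proposition 7.
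- A shortest vector in rank $k$ is found deterministically in time $2^{O(k)}\Phi^{O(1)}$ [13]. Determinism ensures that $w(a)$ is the same for all simplices containing $a$.
- In frame coordinates, $w(a)$ has entries of absolute value at most $\sqrt k$ and a common denominator at most $D$. So all data have bit length $\Phi^{O(1)}$.
- For the vector $y$ of Lemma 6, take $(1,B,B^2,\dots)$ with $B=2^{\Phi^{O(1)}}$ large enough. By Cauchy's root bound it lies on none of the facet hyperplanes.

In the same way, choose a single linear form $\ell'$ that vanishes on no generator of any cone produced. An a priori bound on the bit lengths suffices for this.

**Extracting the coefficients.** We follow [2]. By (2), each $J$ with $|J|=k$ contributes at most $(4k)^{k/2}(\log_2D)^{r-1}$ elementary products. The component of degree $j-d$ of such a product is a rational multiple of
$$\sum_{n_1+\dots+n_k=j}\ \prod_{i\le k}\frac{B_{n_i}(\{\langle w_i^*,g-ts\rangle\})}{n_i!}\cdot\frac{\prod_{i\le k}\langle\xi,w_i\rangle^{n_i}}{\prod_{i\le d}\langle\xi,w_i\rangle}.$$
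This sum has at most $4^r$ terms.

Insert it in (7), substitute $\xi=\ell+\varepsilon\ell'$, and take the constant Laurent coefficient in $\varepsilon$ of each term. Each term involves a quotient of products of at most $d+N$ affine functions of $\varepsilon$, so this costs $\Phi^{O(1)}$ per term. The total (7) is a polynomial in $\varepsilon$. Hence these constant coefficients add up to $E_{d+N-j}(t;\ell)$, and we output them as a list.

**Running time.** For $1\le k\le r\le d$ we have
$$\binom dk k^{k/2}\le(ed/\sqrt k)^k\le(ed/\sqrt r)^r.$$
This gives the first bound. The second follows because $d\le\Phi$, $\log_2D$ may be taken to be $O(\Phi)$, and $2^{O(r)}r^{-r/2}$ is bounded.

**Counting.** Given integral inequalities, add $\delta^i$ to the $i$-th right-hand side, where $\delta>0$ is sufficiently small and of polynomial bit length. This standard perturbation preserves the integer points and makes the polytope empty, or simple and full-dimensional. Find its vertices by trying all $d$-subsets of the inequalities. Apply the algorithm with $r=d$ and $N=0$, and evaluate at $t=1$. The total time is $\Phi^{O(d)}$. ∎

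## 6. Proof of Theorem 4

We store each list in a continued fraction, and detect a zero sum by the size of a higher-dimensional Dedekind sum. Continued fractions were used as an encoding device, for a different problem, by Nguyen and Pak [14].

**Lemma 10.** There is an absolute integer constant $c_*$ with the following property. Given $Q\ge2$ and units $\alpha_1,\dots,\alpha_n$ of $\mathbb Z/Q$, one can construct in polynomial time

- a lattice $H\subseteq\mathbb Z^2$ of index $\Delta\le(2Q)^n$,
- a homomorphism $h:H\to\mathbb Z/Q$, and
- vectors $g_1,\dots,g_n\in H$ with $h(g_i)=\alpha_i$.

Give $(x,y)\in H$ the weight $\omega(x,y)=(\Delta/(Qxy))^2$ if $xy\ne0$, and weight $0$ otherwise. Then:

1. $\omega(g_i)\ge1$ for all $i$, and the total weight of $H$ is at most $c_*n$.
2. For integers $1\le B\le Q$, the vectors not of the form $mg_i$ with $m\in\mathbb Z$, $1\le|m|\le B$, have total weight at most $c_*n/B$.

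*Proof.* Put $\alpha_0=\alpha_{n+1}=0$. Choose integers $c_i\in[Q,2Q)$ with $c_i\alpha_i=\alpha_{i+1}-\alpha_{i-1}$ in $\mathbb Z/Q$. For $1\le i\le n$ define
$$x_{i+1}=c_ix_i+x_{i-1},\qquad y_{i-1}=c_iy_i+y_{i+1},$$
starting from $x_0=y_{n+1}=0$ and $x_1=y_n=1$.

The vectors $g_i=(x_i,(-1)^iy_i)$, for $0\le i\le n+1$, satisfy $g_{i+1}=c_ig_i+g_{i-1}$. So every consecutive pair is a basis of one lattice $H$, of index
$$\Delta=x_{i+1}y_i+x_iy_{i+1}=x_{n+1}\le(2Q)^n.$$
Set $h(g_0)=0$ and $h(g_1)=\alpha_1$. The recursion gives $h(g_i)=\alpha_i$.

For $1\le i\le n$ we have $\Delta=c_ix_iy_i+x_{i-1}y_i+x_iy_{i+1}$. Hence $c_i\le\Delta/(x_iy_i)\le c_i+2$, and $1\le\omega(g_i)\le9$. Since $\omega(mg_i)=m^{-4}\omega(g_i)$, the multiples of $g_1,\dots,g_n$ have total weight $O(n)$. Those with $|m|>B$ have total weight $O(n/B^3)$.

Call the remaining vectors of nonzero weight *stray*. It suffices to show that their total weight is $O(n/Q)$.

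Let $(x,y)$ be stray. The $g_i$ are primitive in $H$, and $g_0,g_{n+1}$ lie on the axes, so $(x,y)$ is parallel to no $g_i$. Therefore
$$|x|y_i+|y|x_i\ge\Delta\qquad(0\le i\le n+1).$$
Choose $i$ with $|y|x_i\le|x|y_i$ and $|y|x_{i+1}\ge|x|y_{i+1}$. Then $2|x|y_i\ge\Delta$ and $2|y|x_{i+1}\ge\Delta$. Since $x_{i+1}y_i\le\Delta$, we get $|xy|\ge\Delta/4$.

A box $|x|\le2^a$, $|y|\le2^b$ contains at most $\max(2,\,8\cdot2^{a+b}/\Delta)$ primitive vectors of $H$. Indeed, if there are more than two, then neighbours in angular order span non-overlapping triangles with the origin. These lie in the box and have area at least $\Delta/2$.

Group the primitive stray vectors into the ranges $2^{a-1}\le|x|<2^a$, $2^{b-1}\le|y|<2^b$, with $a,b\ge1$. Put $l=a+b$. A nonempty range has $2^l>\Delta/4$. It contains $O(2^l/\Delta)$ such vectors, each of weight $O(\Delta^2Q^{-2}4^{-l})$. There are fewer than $l$ ranges for each $l$. Including non-primitive vectors multiplies the total by $\zeta(4)$. So the stray weight is
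$$\ll Q^{-2}\sum_{2^l>\Delta/4}l\,\Delta\,2^{-l}\ll Q^{-2}\log(2\Delta)\ll n/Q.\qquad∎$$

**Step 1: encoding the lists.** Put $B=2k(c_*n)^k$. Let $R$ be the least power of $2$ exceeding $kBA$, and put $Q=R^{k+1}$. Encode an entry $a$ of list $j$ as
$$\hat a=(-1)^j+\sum_{l=1}^{k-1}(\delta_{j,l}-\delta_{j,l+1})R^l+aR^k .$$
This number is odd, so it is a unit modulo $Q$.

Choose $a_j$ from list $j$, and integers $m_j$ with $1\le|m_j|\le B$. Then
$$\sum_jm_j\hat a_j=\sum_j(-1)^jm_j+\sum_{l=1}^{k-1}(m_l-m_{l+1})R^l+\Big(\sum_jm_ja_j\Big)R^k .$$
Each coefficient has absolute value less than $R$, so the sum vanishes modulo $Q$ exactly when all coefficients vanish. Since $k$ is even,
$$\sum_jm_j\hat a_j\equiv0\pmod Q\iff m_1=\dots=m_k\ \text{ and }\ \sum_ja_j=0.\tag{8}$$

**Step 2: a gap.** Apply Lemma 10 to each encoded list, obtaining $H_j,\Delta_j,h_j,\omega_j$. Define
$$\mathcal H=\Big\{(\gamma_1,\dots,\gamma_k)\in\prod_jH_j:\sum_jh_j(\gamma_j)=0\Big\},\qquad\Omega=\sum_{\gamma\in\mathcal H}\prod_j\omega_j(\gamma_j).$$

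If the instance has a solution, (8) with all $m_j=1$ gives $\Omega\ge1$. If it has none, (8) shows that every $\gamma\in\mathcal H$ has a component among the vectors in Lemma 10(2). In that case
$$\Omega\le k\,(c_*n/B)(c_*n)^{k-1}=1/2.$$

**Step 3: a finite formula for $\Omega$.** Put $D=Q\prod_j\Delta_j$, so that $D\mathbb Z^{2k}\subseteq\mathcal H\subseteq\mathbb Z^{2k}$. Note that $\log D=k^{O(1)}n\log(nA)$. Let
$$\mathcal H'=\{z\in\mathbb Z^{2k}:\langle z,\mathcal H\rangle\subseteq D\mathbb Z\},\qquad Z=\mathcal H'\cap[0,D-1]^{2k}.$$
For $\gamma\in\mathbb Z^{2k}$, the average of $e^{2\pi\mathrm i\langle z,\gamma\rangle/D}$ over $z\in Z$ is $[\mathcal H](\gamma)$. On $[0,1]$ we have the absolutely convergent expansion $\sum_{m\ne0}e^{2\pi\mathrm imx}/m^2=2\pi^2B_2(x)$. Therefore
$$\Omega=(2\pi^2)^{2k}\prod_j\Big(\frac{\Delta_j}Q\Big)^2\cdot\frac1{|Z|}\sum_{z\in Z}\prod_{i=1}^{2k}B_2(z_i/D).$$
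Thus $\Omega/\pi^{4k}$ is a rational number determined by the moments
$$\sum_{z\in Z}\prod_iz_i^{n_i},\qquad n_i\in\{0,1,2\}.$$
These moments, and an approximation of $\pi^{4k}$ within ten percent, decide the instance.

**Step 4: moments from simplices.** Consider the points $x=(z,y,y')$ of the lattice $\mathcal H'\times\mathbb Z^{2k}\times\mathbb Z^{2k}$ in the cube $[0,D-1]^{6k}$. For each $i$, impose $n_i$ of the two conditions $y_i<z_i$ and $y_i'<z_i$. The number of points that remain is $\sum_{z\in Z}\prod_iz_i^{n_i}D^{2-n_i}$, which gives the moment.

Partition the points of the cube by the permutation $\sigma$ that sorts their coordinates, with ties resolved in favour of the earlier position. Each condition above is constant on each class. The class of $\sigma$ is the set of lattice points of the simplex
$$0\le x_{\sigma(1)},\qquad x_{\sigma(i)}+\epsilon_i\le x_{\sigma(i+1)}\quad(1\le i<6k),\qquad x_{\sigma(6k)}\le D-1,$$
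where $\epsilon_i=1$ if $\sigma(i)>\sigma(i+1)$, and $\epsilon_i=0$ otherwise. This simplex is full-dimensional, since $D>6k$.

As $\mathcal H'\supseteq D\mathbb Z^{2k}$, its Hermite basis has entries at most $D$. This basis is computable in polynomial time. Using it as coordinates gives $(6k)!$ simplices of the stated bit length, with respect to the standard lattice. This completes the reduction.

**Step 5: $\mathrm W[1]$-hardness.** Clique is $\mathrm W[1]$-hard [10], and we recall its standard reduction to $k$-SUM. Suppose we seek a clique of size $\kappa$ in a graph on $\{1,\dots,n_0\}$. Use unit vectors $e_{ij}$ indexed by ordered pairs $i\ne j$ in $\{1,\dots,\kappa\}$, and form the following lists.

- For each $i$: the vectors $v\sum_{j\ne i}e_{ij}$, where $v$ is a vertex.
- For each $i<j$: the vectors $-ve_{ij}-v'e_{ji}$, where $(v,v')$ is an ordered pair of adjacent vertices.

A zero sum is exactly an ordered clique. Every coordinate of a sum has absolute value less than $n_0$, so we may read the vectors as integers in base $n_0$. Add the list $\{0\}$ if needed to make $k$ even, and pad the lists by repetition. Then $k=O(\kappa^2)$, $n\le n_0^2$ and $\log A=O(\kappa^2\log n_0)$.

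Finally, the number of integer points of a $d$-simplex is $\sum_{j=0}^dE_j(1)$. So an algorithm for the problem of Theorem 3 with time $f(r)\Phi^{O(1)}$ would make Clique fixed-parameter tractable. ∎
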